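\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\title[The decision problem for hyperbolicity]{The decision problem for hyperbolicity of domains in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a domain with smooth real algebraic boundary in the complex projective plane is hyperbolic, in the sense of either Kobayashi or Brody. We also construct such a domain which contains entire curves, all of them Zariski dense. The proofs encode Wang tilings by meromorphic functions and recover them by quasiconformal deformation. By a separate argument, we show that it is undecidable whether two points of an irreducible, possibly singular, projective variety are at Kobayashi distance zero.
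\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Brody \cite{Brody}, a compact complex manifold $X$ is Kobayashi hyperbolic exactly when it contains no \emph{entire curve}, that is, when every holomorphic map $\C\to X$ is constant. For a general complex space, the absence of entire curves is called Brody hyperbolicity, and it is the weaker of the two conditions. See \cite{Kobayashi} and \cite{Lang} for background. Whenever a class of complex spaces is described by finite data, one can ask for an algorithm that recognizes its hyperbolic members.

We consider domains defined by one polynomial inequality. An \emph{algebraic domain} in $\Pro^n=\Pro^n(\C)$ is a non-empty connected set of the form
$$
\Omega=\{[Z]\in\Pro^n : P(Z)>0\},\qquad P(Z)=\sum_{|\alpha|=|\beta|=d}c_{\alpha\beta}Z^\alpha\bar Z^\beta,
$$
where $c_{\alpha\beta}=\overline{c_{\beta\alpha}}\in\Q(i)$ and $0$ is a regular value of $P(Z)/\|Z\|^{2d}$. For $n=1$ the decision problem is trivial, since $\Omega$ is hyperbolic unless it equals $\Pro^1$. We show that it is unsolvable in every higher dimension.

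\begin{theorem}\label{ThmMain}
Let $n\ge 2$. There is an algorithm that attaches to each finite set $T$ of Wang tiles an algebraic domain $\Omega_T\subseteq\Pro^n$ with the following properties.
\begin{itemize}
\item[(a)] If $T$ tiles the plane, then $\Omega_T$ contains a relatively compact entire curve.
\item[(b)] If $T$ does not tile the plane, then $\overline{\Omega}_T$ contains no entire curve, and the Kobayashi pseudodistance of $\Omega_T$ is at least a positive multiple of the Fubini--Study distance.
\end{itemize}
In particular, Kobayashi hyperbolicity and Brody hyperbolicity are both undecidable for algebraic domains in $\Pro^n$.
\end{theorem}

Lang \cite{Lang} conjectured that a projective variety which is not hyperbolic receives a non-constant map from an abelian variety. Such a map would be a finite certificate of non-hyperbolicity. For domains there can be no system of finite certificates, because by Theorem \ref{ThmMain} the non-hyperbolic algebraic domains are not recursively enumerable. The construction also gives a geometric form of this statement.

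\begin{theorem}\label{ThmAperiodic}
There is an algebraic domain $\Omega\subseteq\Pro^2$ which contains a relatively compact entire curve, and such that every entire curve in $\overline\Omega$ is Zariski dense in $\Pro^2$. In particular, $\overline\Omega$ contains no algebraic curve of geometric genus $0$ or $1$.
\end{theorem}

For algebraic varieties, we prove that the equivalence relation defined by the Kobayashi pseudodistance $d_X$ is undecidable.

\begin{theorem}\label{ThmDistance}
There is no algorithm which, given an irreducible projective variety $X$ over $\overline{\Q}\subseteq\C$ and points $p,q\in X(\overline{\Q})$, decides whether $d_X(p,q)=0$.
\end{theorem}

These questions belong to the circle of analogues of Hilbert's tenth problem for rings of functions. Denef \cite{Denef} proved that solvability in $\C[z]$ of polynomial equations with coefficients in $\Z[z]$ is undecidable. The closest earlier result that we know is due to Pheidas and Zahidi \cite{PZ1999}, who proved undecidability for systems with integer coefficients in which specified unknowns must be non-constant polynomials. With entire functions in place of polynomials, that problem includes the recognition of Brody hyperbolic affine varieties; see the survey \cite{PZ2008}. We know of no earlier undecidability result for hyperbolicity in either sense.

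The arguments for polynomials obtain the integers from a discrete family of solutions of a suitable equation, and transcendental solutions destroy this discreteness. We make no attempt to produce the integers. Instead, we store infinitely many symbols along an entire curve, one for each point of a lattice. This follows the point of view of Gromov \cite{Gromov}, who treated entire curves with bounded derivative as analogues of symbolic dynamical systems.

The proof of Theorem \ref{ThmMain} goes as follows. In Section \ref{SecTilings} we turn a tiling into a meromorphic function $s$ whose values along a square grid display the tiles and the colours of their sides. In Section \ref{SecDomains} we use $s$ to perturb the uniformization of a plane curve of genus one, and we remove from $\Pro^2$ the points that would record a violation of the matching rules.

The difficulty is the converse, since an arbitrary entire curve in the remaining set need not be a perturbed uniformization. It can be compared with the curve of genus one only on part of its domain, and it may be branched in an uncontrolled way. The following extension of Bloch's theorem deals with both problems.

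\begin{theorem}\label{ThmLift}
Let $\pi\colon\C\to E=\C/\Lambda$ be the universal covering of an elliptic curve, and let $x\colon E\to\Pro^1$ be a non-constant holomorphic map. Let $B\subseteq\Pro^1$ be a finite set containing the critical values of $x$. Take disjoint closed discs $D_b$ centred at the points $b\in B$, and put $A=\Pro^1\smallsetminus\bigcup_bD_b$.

Let $\xi$ be a non-constant meromorphic function on $\C$, and let $p\colon\xi^{-1}(A)\to E$ be a continuous map with $x\circ p=\xi$. Then, for every compact set $Q\subseteq\C$ with $x(\pi(Q))\subseteq A$, there is a continuous map $j\colon Q\to\xi^{-1}(A)$ such that $p\circ j=\pi$.
\end{theorem}

Theorem \ref{ThmLift} is proved in Section \ref{SecLift}. The method is to shrink the discs by quasiconformal maps and then rescale, and it is taken from Bergweiler's proof \cite{Bergweiler} of the five islands theorem of Ahlfors. Section \ref{SecDistance}, which is independent of the others, proves Theorem \ref{ThmDistance} by simulating counter machines.

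Our results do not settle whether hyperbolicity of \emph{algebraic varieties} is decidable. The proof of Theorem \ref{ThmMain} needs real inequalities, and the varieties used for Theorem \ref{ThmDistance} are singular and covered by rational curves. We also do not know whether Theorem \ref{ThmDistance} holds for smooth varieties.\\

\noindent\textbf{Notation and basic facts.}
\begin{itemize}
\item $\D$ is the unit disc, and entire curves are non-constant by convention. For a connected complex space $X$, the number $d_X(p,q)$ is the infimum of the Poincar\'e lengths of chains of holomorphic discs joining $p$ to $q$. The function $d_X$ is continuous and vanishes along entire curves \cite{Kobayashi}.

\item A \emph{Wang tile} is a unit square with coloured sides. A finite set $T$ of tiles \emph{tiles the plane} if translates of its members can be placed at all points of $\Z^2$ so that adjacent sides have the same colour. By compactness, it suffices to tile arbitrarily large squares. It is undecidable whether $T$ tiles the plane, and there are \emph{aperiodic} sets, which tile the plane but have no tiling invariant under a subgroup of finite index of $\Z^2$ \cite{Berger, Robinson}.

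\item \emph{Rescaling lemma} \cite{Zalcman, Brody}. If $f_k\colon\D\to\Pro^n$ are holomorphic and $\|f_k'(0)\|\to\infty$, then, after composition with affine maps of $\C$, a subsequence converges locally uniformly on $\C$ to an entire curve.

\item \emph{Bloch's theorem} \cite{Bloch}. A non-constant entire function has holomorphic right inverses on discs of arbitrarily large radius.

\item Semialgebraic sets are defined over the real algebraic numbers. First-order statements about them are decidable, and their connected components can be computed \cite{BPR}.
\end{itemize}

\section{Tilings and meromorphic functions}\label{SecTilings}

Let $\Lambda=\Z[i]$, let $\pi\colon\C\to E=\C/\Lambda$ be the projection, and let $O=\pi(0)$. With $\wp$ the Weierstrass function of $\Lambda$ and $e_1=\wp(1/2)>0$, put
$$
u=\wp/e_1,\qquad v=\wp'/(2e_1^{3/2}).
$$
These functions identify $E$ with the curve $v^2=u^3-u$. The set $\Gamma=u^{-1}([-1,1])\subseteq\C$ is the square grid formed by the lines $\Re z\in\frac12+\Z$ and $\Im z\in\frac12+\Z$. The function $u$ vanishes at its vertices, equals $\pm1$ at the midpoints of its edges, and is monotone in between.

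We call \emph{crosses} the components of $\Gamma\cap\{|u|\le 1/2\}$, and \emph{bars} the components of $\Gamma\cap\{|u|\ge1/2\}$. There is one cross around each vertex and one bar inside each edge. Each cross has four \emph{tips}, pointing north, east, south and west, at which it meets the adjacent bars.

Let $T$ be a finite set of Wang tiles. We label the tiles and the colours by integers between $1$ and $k$, and we write $c(t,d)$ for the colour of the tile $t$ in the direction $d$. For $z\in\Gamma$ define
$$
S_z=\begin{cases}
\{t+i\,c(t,d): t\in T\} & \text{if $z$ is a tip with direction $d$},\\
\{\sigma\in\C:\Re\sigma\in\Z\} & \text{if $z$ is any other point of a cross},\\
\{\sigma\in\C:\Im\sigma\in\Z\} & \text{if $z$ is any other point of a bar}.
\end{cases}
$$
This set depends only on $\pi(z)$, so we also write $S_q$ for $q\in\pi(\Gamma)$. At a tip we have $S_z\subseteq\Z[i]$. Hence the function $(z,\sigma)\mapsto\dist(\sigma,S_z)$ is upper semicontinuous on $\Gamma\times\C$.

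\begin{lemma}\label{LemmaDecode}
Suppose that for every compact $Q\subseteq\Gamma$ there is a continuous function $\sigma\colon Q\to\C$ with $\dist(\sigma(z),S_z)<1/2$ for all $z\in Q$. Then $T$ tiles the plane. If there is such a function on all of $\Gamma$ which is invariant under a subgroup $\Lambda'\subseteq\Lambda$, then there is a $\Lambda'$-invariant tiling.
\end{lemma}
\begin{proof}
On a cross contained in $Q$, the function $\Re\sigma$ avoids $\frac12+\Z$, so the integer $t$ nearest to it is constant. Likewise, on a bar contained in $Q$, the integer $c$ nearest to $\Im\sigma$ is constant. If the cross and the bar meet at a tip $z$ with direction $d$, then $t+ic\in S_z$. Thus $t\in T$ and $c=c(t,d)$. Placing the tile $t$ at the centre of each cross, we obtain tilings of arbitrarily large squares. The last assertion follows from the same construction.
\end{proof}

\begin{lemma}\label{LemmaEncode}
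From $T$ one can compute integers $m\ge2$ and $M\ge1$ with $3\nmid m$, and a rational number $\eta>0$, with the following property. If $T$ tiles the plane, then there is a meromorphic function $s$ on $\C$ such that
\begin{itemize}
\item[(i)] $|s|\le M(1+|u|^m)$ on $\C\smallsetminus\Lambda$, and
\item[(ii)] $\dist(s(z+\omega),S_z)\le1/4$ whenever $z\in\Gamma$ and $|\omega|\le\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix continuous, compactly supported functions $\chi_0,\chi_1,\chi_2\colon\Gamma\to\R$, piecewise linear with rational data, as follows. The function $\chi_0$ is $1$ on one cross and $0$ on all other crosses. The function $\chi_1$ is $1$ on one horizontal bar and $0$ on all other bars, and $\chi_2$ is defined in the same way with a vertical bar. Fix also an integer $C_0$ such that $\sum_{\lambda\in\Lambda}|z-\lambda|^{-3}\le C_0$ on $\Gamma$.

The compact set $\Gamma\cup\{\infty\}\subseteq\Pro^1$ has area zero. By the Hartogs--Rosenthal theorem \cite[Chapter II]{Gamelin}, every continuous function on it is a uniform limit of rational functions with poles off this set. Each complementary component contains a point of $\Lambda$, so Runge's theorem allows us to move the poles to $\Lambda$. Thus there are $G_0,G_1,G_2\in\Q(i)(z)$, finite at $\infty$ and with poles only in $\Lambda$, such that
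$$
\sup_{z\in\Gamma}|G_j(z)-z^3\chi_j(z)|<\frac1{24kC_0}.
$$
The left side is a computable real number, so such $G_j$ can be found by enumeration. Put $R_j=G_j/z^3$, and take $m\ge2$ prime to $3$ such that all poles of the $R_j$ have order at most $2m$. We have $R_j(z)=O(|z|^{-3})$ at infinity, and $u$ has a double pole at $0$. Estimating on one period square, we can therefore compute $M$ with
\begin{equation}\label{EqBound}
k\sum_{j=0}^2\sum_{\lambda\in\Lambda}|R_j(z-\lambda)|\le M(1+|u(z)|^m)\qquad (z\notin\Lambda).
\end{equation}
By Cauchy's estimate we can also compute an integer $M'\ge1$ such that every meromorphic function satisfying (i) has derivative bounded by $M'$ within distance $1/8$ of $\Gamma$. Put $\eta=1/(8M')$.

Now suppose that $T$ tiles the plane, with one tile at each vertex of $\Gamma$. Using the labels of the tiles and the colours of their common sides, we get integers $1\le a_{j,\lambda}\le k$ such that
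$$
\sigma(z)=\sum_{\lambda\in\Lambda}(a_{0,\lambda}\chi_0+ia_{1,\lambda}\chi_1+ia_{2,\lambda}\chi_2)(z-\lambda)
$$
belongs to $S_z$ for every $z\in\Gamma$. Define
$$
s(z)=\sum_{\lambda\in\Lambda}(a_{0,\lambda}R_0+ia_{1,\lambda}R_1+ia_{2,\lambda}R_2)(z-\lambda).
$$
This series converges to a meromorphic function, which satisfies (i) by \eqref{EqBound}. On $\Gamma$ we have $|s-\sigma|\le 3kC_0/(24kC_0)=1/8$. Together with the choice of $\eta$, this gives (ii).
\end{proof}

\section{Inverse branches and proof of Theorem \ref{ThmLift}}\label{SecLift}

\begin{proof}[Proof of Theorem \ref{ThmLift}]
Choose $r>0$ and disjoint closed discs $D_b'$, concentric with the $D_b$ and slightly larger, such that $x(\pi(Q'))$ is disjoint from all the $D_b'$. Here $Q'$ is the closed $r$-neighbourhood of $Q$.

For large $k$, let $\phi_k$ be a diffeomorphism of $\Pro^1$ which is the identity outside the $D_b'$, is radial on each $D_b'$, and maps $D_b$ onto the concentric disc of radius $1/k$. At $b=\infty$ we use the reciprocal coordinate. On each component of $x^{-1}(D_b')$, the map $x$ has the form $w\mapsto w^e$. Hence $\phi_k$ lifts to a homeomorphism $\tilde\phi_k$ of $E$ which satisfies $x\circ\tilde\phi_k=\phi_k\circ x$ and is the identity outside the sets $x^{-1}(D_b')$.

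The map $\phi_k$ is quasiconformal. By the measurable Riemann mapping theorem \cite{LV}, there is a quasiconformal homeomorphism $\psi_k\colon\C\to\C$ such that
$$
\xi_k=\phi_k\circ\xi\circ\psi_k
$$
is a non-constant meromorphic function. We are free to compose $\psi_k$ with affine maps. We can thus arrange that $\|\xi_k'(0)\|\to\infty$, and then apply the rescaling lemma. After changing the $\psi_k$ again and passing to a subsequence, $\xi_k$ converges locally uniformly to a non-constant meromorphic function $\xi_\infty$.

The map $p_k=\tilde\phi_k\circ p\circ\psi_k$ is continuous on $\xi_k^{-1}(\phi_k(A))$ and satisfies $x\circ p_k=\xi_k$. The sets $\phi_k(A)$ exhaust $\Pro^1\smallsetminus B$. So each compact subset of $G=\C\smallsetminus\xi_\infty^{-1}(B)$ lies in the domain of $p_k$ for large $k$. On a sufficiently small disc in $G$, and for large $k$, the map $p_k$ is the composition of $\xi_k$ with one of finitely many fixed inverse branches of $x$. By a diagonal argument, a subsequence of the $p_k$ converges locally uniformly on $G$ to a holomorphic map $p_\infty$ with $x\circ p_\infty=\xi_\infty$.

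The set $\C\smallsetminus G$ is discrete. The map $p_\infty$ sends a small punctured disc around any of its points into one component of some $x^{-1}(D_b)$, and such a component is a disc. These singularities are therefore removable, and $p_\infty=\pi\circ g$ for a non-constant entire function $g$. By Bloch's theorem, after adding an element of $\Lambda$ to $g$, there is a holomorphic right inverse $h$ of $g$ on an open disc containing $Q'$.

Since $\xi_\infty\circ h=x\circ\pi$, we have $h(Q')\subseteq G$. Thus $p_k\circ h$ converges to $\pi$ uniformly on a neighbourhood of $Q'$. For large $k$ we can write
$$
p_k(h(w))=\pi(w+e_k(w))\qquad(w\in Q'),
$$
with $e_k$ holomorphic and $|e_k|<r$. Fix such a $k$. By Rouch\'e's theorem, for each $z\in Q$ the equation $w+e_k(w)=z$ has exactly one solution $w(z)$ with $|w(z)-z|<r$, and this solution depends continuously on $z$. Put $j(z)=\psi_k(h(w(z)))$. Then $j(z)\in\xi^{-1}(A)$ and $\tilde\phi_k(p(j(z)))=\pi(z)$. As $\tilde\phi_k$ is injective and fixes $\pi(z)$, we get $p(j(z))=\pi(z)$.
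\end{proof}

\section{The domains}\label{SecDomains}

We return to the notation of Section \ref{SecTilings}. Let $T$ be given, and let $m,M,\eta$ be as in Lemma \ref{LemmaEncode}. Fix an integer $C$ with $|u(z)|\le C\,\dist(z,\Lambda)^{-2}$ for all $z\notin\Lambda$, and put
$$
N=\{O\}\cup\{p\in E\smallsetminus\{O\}:|u(p)|>C\eta^{-2}\}.
$$
This is an open semialgebraic neighbourhood of $O$ contained in $\pi(\{|z|<\eta\})$.

Let $x=u^m\colon E\to\Pro^1$. The degrees of $x$ and $v$ are $2m$ and $3$, which are coprime, so $x$ and $v$ generate the function field of $E$. Let $B$ consist of $\infty$ and the points $b\in\C$ such that $v$ takes fewer than $2m$ values on $x^{-1}(b)$. Then $B$ is finite and contains the critical values of $x$. We make the following choices in order.
\begin{itemize}
\item[(C1)] An algebraic point $\omega\in N$ such that $\Gamma_\omega=\pi(\Gamma)+\omega$ is disjoint from $x^{-1}(B)$. The unsuitable $\omega$ form a closed nowhere dense set.
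\item[(C2)] Disjoint closed discs $D_b$ of rational radius, centred at the points of $B$ and disjoint from $x(\Gamma_\omega)$. We put $A=\Pro^1\smallsetminus\bigcup_bD_b$, so that $\overline A$ is a compact subset of $\C\smallsetminus B$.
\item[(C3)] A rational $\delta>0$ such that $|v(p)-v(p')|>2\delta$ whenever $p\ne p'$ and $x(p)=x(p')\in\overline A$.
\item[(C4)] A rational $\epsilon>0$ such that $\epsilon M\le1$ and $\epsilon M(1+|\xi|)<\delta$ for all $\xi\in\overline A$.
\end{itemize}
Each condition is a first-order statement about semialgebraic sets, so the choices can be made effectively.

We use homogeneous coordinates $[X:Y:Z]$ on $\Pro^2$, and affine coordinates $(\xi,y)=(X/Z,Y/Z)$. Define
$$
\begin{aligned}
F_1&=\{[X:Y:Z]: |Y|\ge4(|X|+|Z|)\},\\
F_2&=\{(\xi,y):\xi\in\overline A,\ |y-v(p)|\ge\delta\text{ for all }p\in x^{-1}(\xi)\},\\
F_3&=\{(x(p),v(p)+\epsilon\sigma): p\in\Gamma_\omega,\ |\epsilon\sigma|\le\delta,\ \dist(\sigma,S_{p-\omega})\ge1/2\}.
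\end{aligned}
$$
The set $F=F_1\cup F_2\cup F_3$ is semialgebraic, since only a bounded range of $\sigma$ occurs. It is also closed: the only limit point of $F_2$ at infinity is $[0:1:0]\in F_1$, and $F_3$ is compact by upper semicontinuity. The part of the line $Z=0$ outside $F$ is the disc $|Y|<4|X|$. We let $U$ be the component of $\Pro^2\smallsetminus F$ containing this disc.

As $[0:1:0]\notin U$, the projection $\xi\colon U\to\Pro^1$ is holomorphic. By (C3) and the definition of $F_2$, each $a\in U$ with $\xi(a)\in A$ can be written uniquely as
\begin{equation}\label{EqTube}
a=\bigl(x(p(a)),\,v(p(a))+\epsilon\sigma(a)\bigr),\qquad p(a)\in E,\quad|\epsilon\sigma(a)|<\delta,
\end{equation}
and $p(a)$ and $\sigma(a)$ depend holomorphically on $a$. Since $a\notin F_3$, we have
\begin{equation}\label{EqRule}
\dist(\sigma(a),S_{p(a)-\omega})<1/2\qquad\text{whenever }p(a)\in\Gamma_\omega.
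\end{equation}

\begin{proposition}\label{PropConverse}
If $U$ contains an entire curve, then $T$ tiles the plane.
\end{proposition}
\begin{proof}
Let $f\colon\C\to U$ be an entire curve. If $\xi\circ f$ were constant, then $f$ would map into a line through $[0:1:0]$ and omit a neighbourhood of this point, contrary to Liouville's theorem. So Theorem \ref{ThmLift} applies to $\xi\circ f$ and $p\circ f$. Let $Q\subseteq\Gamma$ be compact, and let $\tilde\omega\in\C$ be a lift of $\omega$. We obtain a continuous map $j$ on $Q+\tilde\omega$ with $p\circ f\circ j=\pi$. By \eqref{EqRule}, the function $z\mapsto\sigma(f(j(z+\tilde\omega)))$ on $Q$ is as required in Lemma \ref{LemmaDecode}.
\end{proof}

\begin{proposition}\label{PropDirect}
One can compute a compact semialgebraic set $K\subseteq U$ which contains an entire curve if $T$ tiles the plane.
\end{proposition}
\begin{proof}
Let $K_0$ be the set of pairs $(p,\sigma)\in(E\smallsetminus\{O\})\times\C$ such that $|\sigma|\le M(1+|x(p)|)$ and
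$$
\dist(\sigma,S_q)\le1/4\qquad\text{for all $q\in\pi(\Gamma)$ with $p-q\in N$.}
$$
As $\eta\le1/8$, the second condition only concerns points $p$ in a compact subset of $E\smallsetminus\{O\}$, where $\sigma$ is bounded. So $K_0$ is semialgebraic. It is closed in $(E\smallsetminus\{O\})\times\C$ because $N$ is open.

The map $(p,\sigma)\mapsto(x(p),v(p)+\epsilon\sigma)$ from $K_0$ to $\C^2$ is proper. Hence the closure $K_1$ of its image in $\Pro^2$ adds only points of the line $Z=0$. We claim that $K_1\cap F=\emptyset$.

From $v^2=u^3-u$ and $m\ge2$ we get $|v|\le2(1+|x|)$. Thus $|Y|\le3(|X|+|Z|)$ on $K_1$, and $K_1$ misses $F_1$. If $(p,\sigma)\in K_0$ and $x(p)\in\overline A$, then $|\epsilon\sigma|<\delta$ by (C4), so $K_1$ misses $F_2$. Finally, suppose that the image of $(p,\sigma)\in K_0$ is the point of $F_3$ given by $(p',\sigma')$. By (C3) we have $(p,\sigma)=(p',\sigma')$. Taking $q=p-\omega$ in the definition of $K_0$ gives a contradiction. This proves the claim, and it follows that $K=K_1\cap U$ is compact.

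Suppose that $T$ tiles the plane, and let $s$ be given by Lemma \ref{LemmaEncode}. Then $(\pi(z),s(z))\in K_0$ for all $z\notin\Lambda$. So the entire curve
$$
f=[u^m:v+\epsilon s:1]
$$
lies in $K_1$. Its image is connected and meets the line $Z=0$, hence it lies in $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
View $\Pro^2$ as a coordinate plane in $\Pro^n$, and let
$$
U_n=\{[X:Y:Z:W] : [X:Y:Z]\in U,\ W\in\C^{n-2},\ \|W\|<\|(X,Y,Z)\|\}.
$$
This is a connected open semialgebraic set containing $K$. The fibres of $U_n\to U$ are balls, so an entire curve in $U_n$ projects to an entire curve in $U$.

There is an algebraic domain $\Omega$ with $K\subseteq\Omega$ and $\overline\Omega\subseteq U_n$. Indeed, choose a connected domain with smooth boundary having these properties, and write it as $\{\rho>0\}$, where $\rho\colon\Pro^n\to\R$ is smooth and has $0$ as a regular value. Embed $\Pro^n$ in the space of Hermitian matrices by $[Z]\mapsto(Z_a\bar Z_b/\|Z\|^2)_{a,b}$. By the Weierstrass approximation theorem, $\rho$ is a $C^1$ limit of functions $P(Z)/\|Z\|^{2d}$ with $P$ as in the introduction. For a close enough approximation, $0$ is still a regular value, and $\{P>0\}$ is the image of $\{\rho>0\}$ under a diffeomorphism close to the identity.

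Given $P$, we can decide whether it defines an algebraic domain with the required properties. We let $\Omega_T$ be the first one found in an enumeration.

Part (a) follows from Proposition \ref{PropDirect}. If $T$ does not tile the plane, then $\overline\Omega_T$ contains no entire curve by Proposition \ref{PropConverse}. The rescaling lemma then bounds $\|f'(0)\|$ uniformly for all holomorphic $f\colon\D\to\Omega_T$. Composing with automorphisms of $\D$, we see that these maps are uniformly Lipschitz from the Poincar\'e metric to the Fubini--Study metric. This gives (b). The last assertion follows from the undecidability of the tiling problem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmAperiodic}]
Take $\Omega=\Omega_T\subseteq\Pro^2$ with $T$ aperiodic. By Theorem \ref{ThmMain}(a), it contains a relatively compact entire curve. Suppose that some entire curve in $\overline\Omega$ lies in an irreducible algebraic curve. By Picard's theorems, that curve has geometric genus at most $1$, and the entire curve is dense in it for the Euclidean topology. We thus get a non-constant holomorphic map $f\colon R\to U$, where $R$ is a compact Riemann surface of genus at most $1$. As before, $\xi\circ f$ is not constant.

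Enlarge the discs $D_b$ slightly, so that they remain disjoint from each other and from $x(\Gamma_\omega)$, and so that their boundaries contain no critical value of $\xi\circ f$. Let $A'\subseteq A$ be the complement of their interiors, and let $R'$ be a component of $(\xi\circ f)^{-1}(A')$. Then $R'$ is a compact surface with boundary, of genus at most $1$. The map
$$
p\circ f\colon R'\to x^{-1}(A'),
$$
with $p$ as in \eqref{EqTube}, is a branched covering which is unbranched along the boundary. Its target is $E$ with finitely many open discs removed. Attaching a disc to each boundary circle of $R'$, we extend it to a branched covering of $E$ by a closed surface of genus at most $1$.

By the Riemann--Hurwitz formula this covering is unbranched, so it is of the form $\C/\Lambda'\to E$ with $\Lambda'$ of finite index in $\Lambda$. The preimage of $\Gamma_\omega$ lies in $R'$, where $\sigma\circ f$ is defined. Now \eqref{EqRule} and Lemma \ref{LemmaDecode} give a $\Lambda'$-invariant tiling, contrary to the choice of $T$.
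\end{proof}

\section{Counter machines and proof of Theorem \ref{ThmDistance}}\label{SecDistance}

By a \emph{move} we mean a vector $e\in\Z^4$ together with at most four inequalities of the form $\pm n_j\le c$, with $c\in\Z$. The move \emph{applies} to $n\in\Z^4$ if $n$ satisfies these inequalities, and it then takes $n$ to $n+e$. A finite set of moves generates an equivalence relation on $\Z^4$.

\begin{lemma}\label{LemmaMoves}
There is no algorithm which, given a finite set of moves and $n^0,n^1\in\Z^4$, distinguishes the following two cases:
\begin{itemize}
\item[(M1)] $n^0$ is equivalent to $n^1$;
\item[(M2)] the class of $n^0$ is finite and does not contain $n^1$.
\end{itemize}
\end{lemma}
\begin{proof}
Two-counter machines simulate Turing machines \cite[Chapter 14]{Minsky}. Hence the deterministic two-counter machines which accept when started with empty counters are recursively inseparable from those which reject.

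Given a machine, let $n_1,n_2$ be its counters, $n_3$ a clock, and $n_4$ its state. An instruction in the state $q$ gives one or two moves with $e_3=1$. Their conditions are $n_4\le q$, $-n_4\le-q$ and $-n_3\le0$, together with $n_j\le0$ or $-n_j\le-1$ if the counter $j$ is tested. In the accepting state $q_1$, we add three moves which decrease $n_1$, $n_2$ and $n_3$ respectively, subject only to $n_4=q_1$. Let $n^0=(0,0,0,q_0)$, where $q_0$ is the initial state, and let $n^1=(0,0,0,q_1)$.

If the machine accepts, then (M1) holds. If it rejects, its run ends at a point $n^*$ to which no move applies. The accepting state is never left, and in any other state at most one move applies. So the class of $n^0$ is the set of points from which $n^*$ can be reached, and it does not contain $n^1$. Because of the clock, a sequence of moves ending at $n^*$ has length at most $n_3^*$. Thus the class is finite and (M2) holds.
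\end{proof}

Fix a finite set of moves and points $n^0,n^1$. Let $\Pi=(\Pro^1)^{12}$, with coordinates $x_j,w_j,w_j'$ for $1\le j\le4$. To $n\in\Z^4$ we attach the real torus
$$
\Theta_n=\{|x_j|=4^{n_j},\ |w_j|=|w_j'|=1\text{ for all }j\}.
$$
Let $\Theta_n^+$ be its neighbourhood where the logarithms to base $4$ of the twelve moduli differ from their values on $\Theta_n$ by less than $1/5$.

To each move we attach a pair $(Z,g)$. The automorphism $g$ of $\Pi$ multiplies $x_j$ by $4^{e_j}$. The algebraic set $Z\subseteq\Pi$ is the closure of the subset of $(\C^\times)^{12}$ defined by the equations
$$
4^{-c}x_j^{\pm1}=w_l+w_l',
$$
where $\pm n_j\le c$ is the $l$-th inequality of the move. If the move applies to $n$, then $Z$ meets $\Theta_n$, since every number of modulus at most $2$ is a sum of two numbers of modulus $1$. Conversely, if $Z$ meets $\Theta_n^+$, then $\pm n_j-c<\frac12+\frac25<1$ for each inequality, so the move applies to $n$.

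We add twelve pairs $(\Pi,g)$, where $g$ multiplies one coordinate by $(3+4i)/5$. This number has modulus $1$ and is not a root of unity, so these rotations generate a group with dense orbits in each $\Theta_n$. Let $(Z_\mu,g_\mu)$, for $1\le\mu\le r$, be the resulting list.

Let $\Sigma$ be a curve of genus $2$ over $\Q$, let $V=\Sigma^{12}$, and let $\varpi\colon V\to\Pi$ be the product of the hyperelliptic maps, which is a Galois covering. Taking a component of a fibre product, we obtain an irreducible projective variety $W$ with finite surjective morphisms $\phi,\phi_\mu\colon W\to V$ such that
$$
\varpi\circ\phi_\mu=g_\mu\circ\varpi\circ\phi.
$$
By repeating the pairs in our list, we may assume that each $\phi_\mu$ occurs together with its compositions with all deck transformations of $\varpi$.

In $Y=W\times\Pro^1$, consider the disjoint closed sets
$$
Y_\mu=(\varpi\circ\phi)^{-1}(Z_\mu)\times\{2\mu\},\qquad Y_\mu'=(\varpi\circ\phi)^{-1}(g_\mu Z_\mu)\times\{2\mu+1\},
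$$
and let $Y_*$ be the union of all of them. Define $\theta_\mu\colon Y_\mu\cup Y_\mu'\to V$ to be $\phi_\mu$ on $Y_\mu$ and $\phi$ on $Y_\mu'$.

\begin{lemma}\label{LemmaGlue}
One can compute a projective variety $X$ and a surjective morphism $\nu\colon Y\to X$, both over $\overline\Q$, with the following properties. The map $\nu$ restricts to an isomorphism $Y\smallsetminus Y_*\to X\smallsetminus\nu(Y_*)$. On $Y_\mu\cup Y_\mu'$ it is $\theta_\mu$ followed by an embedding of $V$ in the ambient projective space, and these $r$ embeddings have disjoint images.
\end{lemma}
\begin{proof}
The bundle $L=\varpi^*\mathcal O(1,\dots,1)$ is ample, and $\phi_\mu^*L\simeq\phi^*L$. Hence $H=\phi^*L\boxtimes\mathcal O(1)$ is ample on $Y$ and restricts to $\theta_\mu^*L$ on $Y_\mu\cup Y_\mu'$. For large $d$, the bundle $L^d$ is very ample, every section of $H^d$ on $Y_*$ extends to $Y$, and the sections of $H^d$ vanishing on $Y_*$ embed $Y\smallsetminus Y_*$.

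Take a basis of the latter sections. For each $\mu$ and each $s$ in a basis of $H^0(V,L^d)$, add a section of $H^d$ which equals $\theta_\mu^*s$ on $Y_\mu\cup Y_\mu'$ and vanishes on the rest of $Y_*$. These sections define $\nu$, and $X$ is its image. All data are defined over $\overline\Q$ and the stated properties are decidable, so such a morphism can be found by enumeration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDistance}]
The variety $X$ of Lemma \ref{LemmaGlue} is irreducible. Let $p,q\in X$ be the images of algebraic points of $Y$ lying over $\Theta_{n^0}$ and $\Theta_{n^1}$ under $\varpi\circ\phi$. By Lemma \ref{LemmaMoves}, it suffices to prove that $d_X(p,q)=0$ in case (M1) and $d_X(p,q)>0$ in case (M2).

The pull-back of $d_X$ to $Y$ vanishes along the lines $\{a\}\times\Pro^1$. Taking $\mu$ to be a rotation and looking at $Y_\mu'$, we see that it also vanishes on the fibres of $\phi$. So it descends to a continuous pseudodistance $d$ on $V$.

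Suppose that $b,b'\in V$ satisfy $\varpi(b)\in Z_\mu$ and $\varpi(b')=g_\mu\varpi(b)$. Choose $a\in\phi^{-1}(b)$ and $a'\in\phi^{-1}(b')$. After replacing $\mu$ by one of its repetitions we have $\phi_\mu(a)=b'$, and so $\nu(a,2\mu)=\nu(a',2\mu+1)$. Thus $d(b,b')=0$. Applied to a rotation, this shows that $d$ descends to a continuous pseudodistance on $\Pi$. Moreover, $d(\zeta,g_\mu\zeta)=0$ for all $\mu$ and all $\zeta\in Z_\mu$.

By density of the rotation orbits, $d$ vanishes on each $\Theta_n$. If a move takes $n$ to $n+e$, then its set $Z$ meets $\Theta_n$, so $d$ also vanishes between $\Theta_n$ and $\Theta_{n+e}$. Hence $d_X(p,q)=0$ in case (M1).

Now assume (M2), and let $\mathcal C$ be the class of $n^0$. Take a smooth function $\beta$ on $\R^{12}$, supported in $(-1/5,1/5)^{12}$, with $\beta(0)=1$. Put
$$
\Phi=\sum_{n\in\mathcal C}\beta\bigl(\log_4|x|-n,\ \log_4|w|,\ \log_4|w'|\bigr),
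$$
where the logarithms are taken coordinatewise. As $\mathcal C$ is finite, $\Phi$ extends by zero to a smooth function on $\Pi$.

We claim that $\Phi(g_\mu\zeta)=\Phi(\zeta)$ for $\zeta\in Z_\mu$. This is clear for the rotations. For a move with vector $e$, both sides vanish unless $\zeta\in\Theta_n^+$ for some $n$. In that case the move applies to $n$, so $n\in\mathcal C$ if and only if $n+e\in\mathcal C$. The claim follows.

Therefore $\Phi\circ\varpi\circ\phi$ agrees with $\Phi\circ\varpi\circ\theta_\mu$ on $Y_\mu\cup Y_\mu'$. It descends to a function $\Phi_X$ on $X$, with $\Phi_X(p)=1$ and $\Phi_X(q)=0$.

Let $h\colon\D\to X$ be holomorphic. If its image lies in $\nu(Y_*)$, then $h$ maps into one of the embedded copies of $V$. Otherwise $h$ lifts to $Y$, because $\nu$ is birational and $Y$ is projective. In both cases $\Phi_X\circ h=\Phi\circ\varpi\circ\tilde h$ for a holomorphic map $\tilde h\colon\D\to\Sigma^{12}$. By the Schwarz--Pick lemma on each factor, $\Phi_X\circ h$ is Lipschitz for the Poincar\'e metric, with a constant $\kappa>0$ independent of $h$. Summing along any chain of discs from $p$ to $q$, we obtain $d_X(p,q)\ge1/\kappa>0$.
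\end{proof}

\end{document}
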